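# Stable conical singularities of fully nonlinear elliptic and parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether the singularities of solutions to a uniformly elliptic equation $G(D^2u)=0$ can be removed by perturbing the data, and we show that in dimensions $n\ge5$ they cannot in general. We construct a smooth uniformly elliptic $G$ and a $C^0$-open set of boundary values for which the solution has unbounded second derivatives along a $C^1$ submanifold of codimension five. For $\partial_tu=G(D^2u)$ we find open sets of smooth data whose solutions develop such singularities in finite time and then keep them. The proof rests on a homogeneous solution that is stable in the sense used for special Lagrangian cones, and on letting the singularity move.

## 1 Introduction

### 1.1 Singular solutions of fully nonlinear equations

Let $G$ be a smooth uniformly elliptic function of a symmetric $n\times n$ matrix. The Dirichlet problem for $G(D^2u)=0$ in a ball has a unique viscosity solution, which is $C^{1,\alpha}$ in the interior. It is smooth if $n=2$, by work of Nirenberg, or if $G$ is convex or concave, by work of Evans and Krylov (see [3]). In general it is smooth outside a closed set of dimension less than $n$, by Armstrong, Silvestre and Smart [1].

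Singularities do occur. Nadirashvili and Vlăduţ [13] found a solution that is not $C^2$ in dimension twelve. Nadirashvili, Tkachev and Vlăduţ [12] found one in dimension five, and [14] gives solutions in dimension five that are not $C^{1,1}$.

These examples are exact homogeneous solutions, so they have very special boundary values. In many other elliptic problems a small change of the data destroys such singularities. This happens for area minimizing hypersurfaces in dimension eight (Hardt and Simon [8], Smale [18]), for the obstacle problem in low dimensions (Figalli, Ros-Oton and Serra [7]), and for certain harmonic maps (Li [10]). This leads to two questions.

1. Is the solution of $G(D^2u)=0$ classical for generic boundary values?
2. Can a solution of $\partial_tu=G(D^2u)$ with smooth data become singular, and can it then stay singular?

The stationary examples do not answer the second question, since a solution with smooth data might approach them only as $t\to\infty$. Silvestre [16] studied whether a solution can flow into a singularity. He built an example with an isolated singular point in space-time, verified with the aid of a numerical computation. To our knowledge no earlier singular solution of either equation has been shown to survive all small perturbations of its data.

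### 1.2 Results and overview of this paper

For every $n\ge5$ we answer the first question negatively and the second positively. We find a smooth uniformly elliptic $G$, an exponent $\gamma<1$, and a nonempty $C^0$-open set of boundary values for which the solution is not $C^{1,\gamma}$. For these boundary values no $C^2$ function even solves the equation up to a small uniform error. The parabolic solution with the same boundary values is singular at all large times, whatever its initial value. The precise statement is Theorem 5.7.

The guiding idea comes from Behrndt's work [2] on Lagrangian mean curvature flow. Following Joyce [9], a special Lagrangian cone is called stable if its homogeneous harmonic functions of low order all come from symmetries. Behrndt shows that singularities modelled on stable cones persist, because these discrete asymptotics can be absorbed by moving and rotating the cones. We use the same mechanism.

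Our cone is the function of [12, 14], but our operator is new. We first design a linear operator for which the cone is stable, and then build a nonlinear operator with that linearization. Since we want $C^0$-open sets of data, we replace the inverse function theorem argument of [2] by an iteration over scales, as in Caffarelli's theory [3] and Simon's blow-up method [17]. The role of low order homogeneous solutions in perturbing cones goes back to Caffarelli, Hardt and Simon [4].

In Section 2 we recall the facts we need about viscosity solutions. In Section 3 we construct the stable cone and the operator. In Section 4 we find the discrete asymptotics of the linearized equation. In Section 5 we show that the singularities persist and prove the main result.

## 2 Viscosity solutions

### 2.1 Some notions from the theory of viscosity solutions

We write $\mathrm{Sym}(n)$ for the symmetric matrices and $M:N=\operatorname{tr}MN$. For $\Lambda>1$ the Pucci operators are
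$$\mathcal M^+(M)=\Lambda\operatorname{tr}M_+-\Lambda^{-1}\operatorname{tr}M_-,\qquad \mathcal M^-(M)=-\mathcal M^+(-M).$$

**Definition 2.1.** A function $G:\mathrm{Sym}(n)\to\mathbb R$ is *uniformly elliptic* if, for some $\Lambda$, we have $G(M)-G(N)\le\mathcal M^+(M-N)$ for all $M,N$. The *singular set* of a function is the complement of the largest open set on which it is $C^2$.

All equations and differential inequalities are meant in the viscosity sense. We use the elliptic and parabolic comparison principles [5] freely.

**Lemma 2.2.** *Let $W$ be $C^1$, and suppose that $W$ is a $C^2$ solution of $G(D^2W)=0$ outside a proper linear subspace $Z$. Then $W$ is a viscosity solution everywhere.*

*Proof.* Suppose $W-\varphi$ has a strict local minimum at $X_0$. Let $l\neq0$ be a linear function vanishing on $Z$. Then $W-\varphi-\varepsilon|l|$ has local minima $X_\varepsilon\to X_0$. Since $W-\varphi$ is $C^1$, we have $l(X_\varepsilon)\ne0$. Hence $G(D^2\varphi(X_\varepsilon))\le0$, and we let $\varepsilon\to0$. Maxima are treated in the same way. ∎

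### 2.2 Interior estimates

We use three known results. The first is [3, Prop. 4.10 and Thm. 5.3].

**Theorem 2.3.** *If $\mathcal M^+(D^2v)\ge-K$ and $\mathcal M^-(D^2v)\le K$ in $B_1$, then on compact subsets a Hölder norm of $v$ is bounded by $C(\sup|v|+K)$. If $G(D^2W)=0$ and $|G(D^2u)|\le K$, then $v=u-W$ satisfies such inequalities, with $CK$ in place of $K$ and a larger $\Lambda$.*

The second is Savin's small perturbation theorem [15], with a Hölder right hand side as in [6].

**Theorem 2.4.** *Let $G$ be uniformly elliptic, and of class $C^2$ with $|D^2G|\le K$ on $\{|M|\le1/K\}$. Let $0<\alpha<1$. There is $\varepsilon_1=\varepsilon_1(n,\Lambda,K,\alpha)>0$ such that every solution of $G(D^2v)=f$ in $B_1$ with $\sup|v|+\|f-G(0)\|_{C^\alpha}\le\varepsilon_1$ is $C^{2,\alpha}$ in $B_{1/2}$.*

Smoothness of $G$ is needed only near $0$, because the proof approximates $v$ by quadratic polynomials whose Hessians remain $O(\varepsilon_1)$. The third result is due to Wang [19, §4].

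**Theorem 2.5.** *Let $G$ be uniformly elliptic with $G(0)=0$, and let $u$ be a bounded solution of $\partial_tu=G(D^2u)$ in $B_3\times(-\tau,\tau)$. Then $\partial_tu$ exists, and its $C^{\alpha_1}$ norm on $B_2\times[-\tau/2,\tau/2]$ is at most $C\sup|u|$. Here $\alpha_1>0$ depends only on $n,\Lambda$, and $C$ only on $n,\Lambda,\tau$.*

## 3 A stable cone

### 3.1 The Cartan cubic

Identify $\mathbb R^5$ with the traceless symmetric $3\times3$ matrices, with $|x|^2=\frac23\operatorname{tr}x^2$. The group $SO(3)$ acts by conjugation. We set
$$P(x)=4\det x,\qquad r=|x|,\qquad z=P|_{S^4},\qquad w_\kappa=r^\kappa z .$$

Let $\theta_i=\theta+2\pi(i-1)/3$ for $i=1,2,3$, and let $\sigma_i=\sin^2\theta_i$. Every point of $S^4$ is conjugate to
$$x(\theta)=\operatorname{diag}(\cos\theta_1,\cos\theta_2,\cos\theta_3)$$
for one $\theta\in[0,\pi/3]$, and there $z=\cos3\theta$. For $0<\theta<\pi/3$ the stabilizer of $x(\theta)$ is the group $\Gamma$ of the four diagonal matrices in $SO(3)$.

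An orthonormal frame at $x(\theta)$ is given by $e_r=x(\theta)$, $e_0=x'(\theta)$ and $e_i=\frac{\sqrt3}2(E_{jk}+E_{kj})$, where $\{i,j,k\}=\{1,2,3\}$. Let $Y_i$ be the left invariant vector field on $SO(3)$ that generates rotation about the $i$-th axis. It corresponds to $\pm2\sin\theta_i\,e_i$, and the Hessian on $S^4$ satisfies
$$\nabla^2\varphi(e_0,e_0)=\partial_\theta^2\varphi,\qquad \nabla^2\varphi(e_i,e_i)=\frac{Y_i^2\varphi}{4\sigma_i}+\cot\theta_i\,\partial_\theta\varphi. \tag{1}$$

We use the following elementary identities:
$$\cos3\theta\cos\theta_i=(1-\sigma_i)(1-4\sigma_i),\qquad \sin3\theta\sin\theta_i=\sigma_i(3-4\sigma_i),$$
$$\sin3\theta\cot\theta_i=z+2\cos\theta_i,\qquad \sum\cos\theta_i=\sum\sin\theta_i=\sum\sin\theta_i\cos\theta_i=0,$$
$$\sum\sigma_i=\frac32,\quad\sum\sin^3\theta_i=-\frac34\sin3\theta,\quad\sum\frac1{\sin\theta_i}=\frac3{\sin3\theta},\quad\sum\frac1{\sigma_i}=\frac9{\sin^23\theta}.$$

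Let $H_\kappa$ be the restriction of $D^2w_\kappa$ to $S^4$. By (1) and $\Gamma$-invariance, $H_\kappa$ acts on $\operatorname{span}(e_r,e_0)$ and on $e_i$ by
$$\begin{pmatrix}\kappa(\kappa-1)z&-3(\kappa-1)\sin3\theta\\-3(\kappa-1)\sin3\theta&(\kappa-9)z\end{pmatrix}\quad\text{and}\quad h_i=(\kappa-3)z-6\cos\theta_i. \tag{2}$$

The next lemma is in substance contained in [12, 14]. We include a proof of the form we need.

**Lemma 3.1.** *Let $H=H_2$. The map $(s,x)\mapsto sH(x)$ is an immersion of $(0,\infty)\times S^4$. If $H(x)\ge sH(x')$ with $s>0$, then $s=1$ and $x=x'$.*

*Proof.* By (2) with $\kappa=3$, the eigenvalues of $D^2P$ on $S^4$ are $\pm6$ and $-6\cos\theta_i$. Hence $\Delta P=0$ and $|D^2P|^2=126r^2$. Also $|DP|^2=9r^4$.

Define a linear map $b:\mathrm{Sym}(5)\to\mathbb R^5$ by $b(M)\cdot\xi=D^2P(\xi):M$. On $S^4$ we have
$$H=D^2P-DP\otimes x-x\otimes DP-PI+3P\,x\otimes x,$$
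and so $b(H)=126x-36x+6P\,DP$. This is the gradient of $45r^2+3P^2$, whose Hessian is at least $54I$ on the unit ball. Thus $H$ is an embedding of $S^4$.

By (2), $\operatorname{tr}H=-8z$ and $|H|^2=72+38z^2$. So the quadratic form $|M|^2-\frac{19}{32}(\operatorname{tr}M)^2$ equals $72$ on the image of $H$. The first claim follows.

The characteristic polynomial of the block in (2), evaluated at $h_i$, is $9(4c^2-1)(1-c^2)(1+4c^2)$ with $c=\cos\theta_i$. Since $\cos\theta_2\le-\frac12\le\cos\theta_3\le\frac12\le\cos\theta_1$, the smallest, middle and largest eigenvalues of $H$ are $h_1,h_3,h_2$. We have $h_1<0<h_2$, and $h_2$ is strictly decreasing in $z$. Moreover
$$h_3=z\,g(z),\qquad g=\frac{3+4\cos^2\theta_3}{3-4\cos^2\theta_3},$$
where $g$ is a positive, strictly increasing function of $|z|$.

Now let $H(x)\ge sH(x')$, and write $z,z'$ for the values at $x,x'$. Comparing traces and middle eigenvalues gives
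$$z\le sz',\qquad zg(z)\ge sz'g(z').$$

- If $z'>0$, then $z>0$ and $g(z)\ge g(z')$. So $z\ge z'$ and $s\ge1$, and comparing $h_2$ gives $s=1$, $z=z'$.
- If $z'<0$, then $z<0$. We apply the previous case to $H(-x')\ge s^{-1}H(-x)$.
- If $z'=0$, then $z=0$, and comparing $h_1$ and $h_2$ gives $s=1$.

In all cases $H(x)-H(x')$ is nonnegative and traceless. Hence it vanishes, and $x=x'$. ∎

### 3.2 The linear operator

We now choose the operator that will become the linearization at $w_\kappa$. It depends on $\kappa\le2$, a number $\eta>0$, and a smooth function $\chi:[-1,1]\to(0,1]$ that equals $1$ near $\pm1$. Put
$$\mu(\alpha)=\alpha+\eta\alpha(\alpha-1),\qquad m=\mu(\kappa),\qquad a_0=\frac m{18}\chi(z),$$
$$3\beta=(2-\kappa)\bigl(1+\eta(\kappa-1)\bigr)+(9-2\kappa)a_0,$$
and for $i=1,2,3$ put
$$a_i=\tfrac23(1-a_0)\sigma_i+\left(\tfrac m9-a_0\right)\cos3\theta\cos\theta_i-\beta\sin3\theta\sin\theta_i. \tag{3}$$
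Then $a_0+a_1+a_2+a_3=1$. Define
$$a=\eta\,e_r\otimes e_r+\sum_{j=0}^3a_j\,e_j\otimes e_j,\qquad Lv=a:D^2v,$$
where $a$ is extended to be $SO(3)$-equivariant and homogeneous of degree zero.

**Lemma 3.2.** *We can fix $\chi$ and $\eta$ such that the following holds for all $\kappa\le2$ close to $2$. The tensor $a$ is smooth and positive definite on $S^4$, and*
$$a_i>\tfrac5{12}\sigma_i\ \ (i=1,2,3),\qquad \eta<\min a_0,\qquad 1<m<\tfrac{25}{12}.$$

*Proof.* Write $\sigma=\sigma_i$, so that $z^2=1-\sigma(3-4\sigma)^2$. For $\kappa=2$ and $\eta=0$, formula (3) gives
$$a_i-\tfrac5{12}\sigma=\tfrac29(1-2\sigma)^2+\tfrac{\sigma}{36}-\tfrac19\chi(z)\left(1-\tfrac43\sigma\right)(1+2\sigma).$$
The sum of the first two terms is positive on $[0,1]$. We have $z=\pm1$ only at $\sigma=0$ and $\sigma=\frac34$, and at these values the whole expression is positive with $\chi=1$. So it is positive on $[0,1]$ if $\chi$ is small outside a small neighbourhood of $\pm1$. Fix such a $\chi$. By continuity the stated inequalities hold for small $\eta$ and $\kappa$ near $2$.

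It remains to check smoothness at $z=\pm1$. There $m/9=2a_0$ on a neighbourhood, so $a_i-a_0=b_1\sigma_i+b_2\sigma_i^2$ with constants $b_1,b_2$. The tensor $T=\sum\sigma_ie_i\otimes e_i$ equals $\frac14\sum[J_i,x]\otimes[J_i,x]$, where $J_i$ is the standard basis of $\mathfrak{so}(3)$. It is therefore polynomial in $x$. So near $z=\pm1$ the tensor
$$a=\eta\,x\otimes x+a_0(I-x\otimes x)+b_1T+b_2T^2$$
is smooth. ∎

By (1) and the identities of §3.1,
$$L=\eta\partial_r^2+r^{-1}\partial_r+r^{-2}\mathcal D,\qquad \mathcal D=\mathcal R+\sum_{i=1}^3\frac{a_i}{4\sigma_i}Y_i^2,$$
$$\mathcal R=a_0\partial_\theta^2+\left(\tfrac m3-3a_0\right)\cot3\theta\,\partial_\theta .$$
Thus $L(r^\alpha\varphi)=0$ if and only if $-\mathcal D\varphi=\mu(\alpha)\varphi$.

**Lemma 3.3.** *On $\mathbb R^5\setminus\{0\}$ we have $Lw_\kappa=0$ and $L\partial_\xi w_\kappa=0$ for all $\xi\in\mathbb R^5$.*

*Proof.* The first equation holds because $\mathcal Rz=-mz$.

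For the second, consider the linear form $\xi\mapsto a:D^3w_\kappa(\xi)$ at $x(\theta)$. It vanishes on $e_1,e_2,e_3$ by $\Gamma$-invariance. On $e_r$ it equals $(\kappa-2)Lw_\kappa=0$.

To evaluate it on $e_0$, differentiate (2), using $e_r'=e_0$ and $e_0'=-e_r$. This gives
$$D^3w_\kappa(e_r,e_r,e_0)=3(\kappa-1)(2-\kappa)\sin3\theta,\qquad D^3w_\kappa(e_0,e_0,e_0)=(33-9\kappa)\sin3\theta,$$
$$D^3w_\kappa(e_i,e_i,e_0)=3(3-\kappa)\sin3\theta+6\sin\theta_i .$$
By (3), $\sum a_i\sin\theta_i=-\frac12(1-a_0+3\beta)\sin3\theta$. So the value on $e_0$ is
$$\bigl[3(2-\kappa)(1+\eta(\kappa-1))+(27-6\kappa)a_0-9\beta\bigr]\sin3\theta=0.$$
∎

### 3.3 Stability of the cone

The following definition is the analogue of Joyce's [9].

**Definition 3.4.** The cone $w_\kappa$ is *stable* for $L$ if every homogeneous solution of $Lv=0$ with degree in $[0,\kappa]$ is a linear combination of the twelve functions $1$, $x_j$, $\partial_jw_\kappa$ and $w_\kappa$.

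These twelve functions come from adding an affine function to $w_\kappa$, translating it, and multiplying it by a constant.

**Proposition 3.5.** *The operator $\mathcal D$ is self-adjoint for a smooth measure $\nu$ on $S^4$. The eigenfunctions of $-\mathcal D$ with eigenvalue at most $m$ span the restrictions of the twelve functions above. In particular $w_\kappa$ is stable.*

*Proof.* Let $\rho(\theta)>0$ solve $(a_0\rho)'=(\frac m3-3a_0)\cot3\theta\,\rho$. Let $d\nu$ be the product of $\rho\,d\theta$ and Haar measure. Near each endpoint $\rho$ is a multiple of $\sin3\theta$, so $\nu$ is a smooth positive multiple of the round measure. The operator $-\mathcal D$ is associated with the form
$$\mathcal E(\varphi)=\int\Bigl(a_0|\partial_\theta\varphi|^2+\sum_i\frac{a_i}{4\sigma_i}|Y_i\varphi|^2\Bigr)d\nu .$$

We decompose $L^2(\nu)$ under $SO(3)$. Let $V_l$ denote the harmonic polynomials of degree $l$ on $\mathbb R^3$. A function in the component of type $l$ is a function $f(\theta)$ with values in $V_l\otimes V_l^\Gamma$, and on it $-\sum Y_i^2=l(l+1)$. For $l=0,1,2,3$ the space $V_l^\Gamma$ has dimension $1,0,2,1$.

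*The case $l\ge4$.* By Lemma 3.2,
$$\mathcal E(\varphi)\ge\tfrac5{48}\cdot20\,\|\varphi\|^2=\tfrac{25}{12}\|\varphi\|^2,$$
so all eigenvalues exceed $m$.

*The case $l=0$.* Here $\mathcal D=\mathcal R$ is a Sturm–Liouville operator. The eigenfunction $z$ has exactly one zero. So the two lowest eigenvalues are $0$ and $m$, and both are simple. In particular
$$\int a_0|f'|^2\rho\,d\theta\ge m\int|f|^2\rho\,d\theta\qquad\text{whenever}\quad\int f\rho\,d\theta=0. \tag{4}$$

*The case $l=2$.* The condition $\int f\rho\,d\theta=0$ has codimension ten. Under this condition, (4) and Lemma 3.2 give $\mathcal E(\varphi)\ge(m+\frac58)\|\varphi\|^2$. So at most ten eigenvalues are at most $m$.

The functions $x_j$ and $\partial_jw_\kappa$ are eigenfunctions of type $2$, with eigenvalues $\mu(1)$ and $\mu(\kappa-1)$, both less than $m$. They are linearly independent, since the $x_j$ are odd, the $\partial_jw_\kappa$ are even, and $w_\kappa$ is not invariant under any translation. They therefore account for all ten.

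*The case $l=3$.* The space $V_3^\Gamma$ is spanned by the product of the three coordinates, on which $Y_i^2=-4$. So $-\mathcal D=-\mathcal R+V$, where
$$V=\sum_i\frac{a_i}{\sigma_i}=2(1-a_0)+(m-9a_0)\cot^23\theta-3\beta .$$
A direct computation gives
$$(-\mathcal R+V)\sin3\theta=(2+7a_0-3\beta)\sin3\theta=\bigl(m+2(\kappa-1)(a_0-\eta)\bigr)\sin3\theta .$$
A smooth $f$ of finite energy vanishes at both endpoints. Writing $f=\tilde f\sin3\theta$ and integrating by parts, we get
$$\mathcal E(\varphi)\ge\int\bigl(m+2(\kappa-1)(a_0-\eta)\bigr)|\varphi|^2d\nu .$$
Since $\eta<\min a_0$, all eigenvalues exceed $m$. ∎

### 3.4 The nonlinear operator

Let $\Sigma_\kappa=\{sH_\kappa(x):s>0,\ x\in S^4\}$. By Lemma 3.3, $a(x)$ is orthogonal to $\Sigma_\kappa$ at $sH_\kappa(x)$.

**Lemma 3.6.** *There is $c>0$ such that the following holds for all $\kappa\le2$ close to $2$. For $x,x'\in S^4$ and $s\in[0,1]$, both matrices $\pm(H_\kappa(x)-sH_\kappa(x'))$ have an eigenvalue at least $c(|x-x'|+1-s)$.*

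*Proof.* Let $\kappa=2$, and consider the quotients
$$\frac{H(x)-sH(x')}{|x-x'|+1-s}.$$
They are indefinite, by Lemma 3.1 and because $h_1<0<h_2$. Their other limit points are nonzero tangent vectors of $\Sigma_2$. These are orthogonal to a positive definite matrix, so they are indefinite too. Compactness gives the claim for $\kappa=2$. Replacing $H$ by $H_\kappa$ changes the quotients by $O(2-\kappa)$, uniformly. ∎

From now on we fix $\kappa\in(1,2)$ such that Lemmas 3.2 and 3.6 hold, and write $w=w_\kappa$ and $\Sigma=\Sigma_\kappa$. By Lemma 3.6, $\Sigma$ is an embedded submanifold. The next proposition refines the extension method of [13] by also prescribing the derivative.

**Proposition 3.7.** *There is a uniformly elliptic $F:\mathrm{Sym}(5)\to\mathbb R$, positively homogeneous of degree one and smooth near $\Sigma$, such that*
$$F(D^2w(x))=0,\qquad DF(D^2w(x))=a(x)\qquad\text{for }x\neq0 .$$

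*Proof.* Regard $a$ as a normal field along $\Sigma$. On a conical tubular neighbourhood of $\Sigma$, with nearest point projection $\pi$, put
$$F_0(M)=a(\pi M):(M-\pi M),$$
and set $F_0(0)=0$. Then $F_0$ is homogeneous of degree one, $F_0=0$ on $\Sigma$, and $DF_0=a$ on $\Sigma$.

We claim that if $\Lambda$ is large and $U$ is a thin closed conical neighbourhood of $\Sigma$, with $0$ included, then
$$F_0(M)-F_0(N)\le\mathcal M^+(M-N)\qquad\text{for }M,N\in U. \tag{5}$$

First suppose $|M-N|\le c_1\max(|M|,|N|)$, with $c_1$ small. Then the segment from $N$ to $M$ stays in a region where $\Lambda^{-1}I\le DF_0\le\Lambda I$, and (5) follows.

Now suppose the opposite inequality holds. If $U$ is thin, then $F_0(M)$, $F_0(N)$, $M-\pi M$ and $N-\pi N$ are all small compared with $|M-N|$. By Lemma 3.6, $M-N$ has an eigenvalue at least $c_2|M-N|$. So $\mathcal M^+(M-N)\ge|M-N|$ for large $\Lambda$, and (5) follows again.

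Finally define
$$F(M)=\inf_{N\in U}\bigl(F_0(N)+\mathcal M^+(M-N)\bigr).$$
By (5), $F$ is finite and equals $F_0$ on $U$. It is homogeneous, and it is uniformly elliptic because $\mathcal M^+$ is subadditive. ∎

For $n\ge5$ we write $X=(x,y)\in\mathbb R^5\times\mathbb R^{n-5}$ and regard $w$ as a function of $X$. When $n=5$, all references to $y$ are to be ignored. Let $\zeta\ge0$ be a compactly supported mollifier on $\mathrm{Sym}(n)$, and put
$$\mathbb F(M)=F(M_{xx})+\operatorname{tr}M_{yy},\qquad G_\varepsilon(M)=\int\bigl(\mathbb F(M+\varepsilon N)-\mathbb F(\varepsilon N)\bigr)\zeta(N)\,dN .$$
By Lemma 2.2, $\mathbb F(D^2w)=0$ on $\mathbb R^n$. The operators $G_\varepsilon$ are smooth and uniformly elliptic, with a constant independent of $\varepsilon$. They satisfy
$$G_\varepsilon(0)=0,\qquad |G_\varepsilon-\mathbb F|\le C\varepsilon,\qquad G_{s\varepsilon}(sM)=sG_\varepsilon(M)\quad(s>0). \tag{6}$$

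## 4 Linear equations with conical singularities

Let $\mu_*$ be the smallest eigenvalue of $-\mathcal D$ above $m$. Fix $\delta>0$ with
$$\kappa+2\delta<2,\qquad \mu(\kappa+2\delta)<\mu_* .$$
Note that $r^{1-1/\eta}$ is a positive solution of $Lv=0$ that tends to infinity at the origin.

### 4.1 Discrete asymptotics at an isolated singularity

**Lemma 4.1.** *Let $v$ be smooth on $B_1\setminus\{0\}\subset\mathbb R^5$, with $|v|\le1$ and $|Lv|\le1$. Then there are an affine function $\ell$, a vector $\xi$ and a number $c$, all bounded by $C$, such that*
$$|v-\ell-\xi\cdot Dw-cw|\le Cr^{\kappa+2\delta}\qquad\text{on }B_{1/2}\setminus\{0\}.$$

*Proof.* Expand $v(r,\cdot)$ in eigenfunctions of $\mathcal D$. Each of the twelve low coefficients solves
$$\eta f''+\frac{f'}r-\frac{\mu(\alpha)}{r^2}f=O(1),\qquad\alpha\in\{0,\kappa-1,1,\kappa\}.$$
The homogeneous equation has the solution $r^\alpha$ and a second solution that is unbounded. Since $f$ is bounded, $f=c_\alpha r^\alpha+O(r^2)$.

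Let $\Phi(r)$ be the $L^2(\nu)$ norm of the remaining part of $v(r,\cdot)$. Where $\Phi>0$ we have
$$\eta\Phi''+\frac{\Phi'}r-\frac{\mu_*}{r^2}\Phi\ge-C .$$
By the choice of $\delta$, the function $C'r^{\kappa+2\delta}+\varepsilon r^{1-1/\eta}$ is a supersolution for large $C'$. The maximum principle and the limit $\varepsilon\to0$ give $\Phi\le C'r^{\kappa+2\delta}$.

We now have the asserted bound in $L^2$ on spheres. Interior estimates for $L$ on dyadic annuli turn it into a pointwise bound. ∎

### 4.2 Discrete asymptotics along a singular plane

**Proposition 4.2.** *Let $v$ be continuous on $B_1\subset\mathbb R^n$ with $|v|\le1$, and let $(L+\Delta_y)v=0$ on $\{x\ne0\}$. Then there are an affine function $\ell$, a vector $\xi$, a $5\times(n-5)$ matrix $A$ and a number $c$, all bounded by $C_1$, such that*
$$|v-\ell+(\xi+Ay)\cdot Dw-cw|\le C_1|X|^{\kappa+2\delta}\qquad\text{on }B_{1/4}.$$
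*The constant $C_1$ does not depend on $v$.*

*Proof.* We first show that $v$ satisfies the inequalities of Theorem 2.3, with $K=0$, also on $\{x=0\}$. Suppose $v-\varphi$ has a strict local minimum at $X_0$. Then $v+\varepsilon r^{1-1/\eta}-\varphi$ has local minima $X_\varepsilon\to X_0$ outside $\{x=0\}$. At these points $(L+\Delta_y)\varphi\le0$, and hence $\mathcal M^-(D^2\varphi(X_0))\le0$. The other inequality is proved in the same way.

The same argument applies to difference quotients of $v$ in $y$. Iterating Theorem 2.3 as in [3, §5.3], we find that all $y$-derivatives of $v$ are continuous and bounded on $B_{3/4}$.

So a rescaled Lemma 4.1 applies to $v(\cdot,0)$ and to each $\partial_{y_j}v(\cdot,0)$. For the latter it gives
$$\partial_{y_j}v(x,0)=c_j+\xi_j\cdot Dw+O(r).$$
The claim now follows from $v(x,y)=v(x,0)+y\cdot D_yv(x,0)+O(|y|^2)$. ∎

Every term in this expansion is a motion of the cone. The new term $(Ay)\cdot Dw$ tilts the singular plane.

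## 5 Solutions with conical singularities

### 5.1 Tilted cones

Tilting is not a symmetry of $\mathbb F$, so we first construct exact tilted solutions.

**Lemma 5.1.** *For small $A$ there are $\kappa(A)$ and $\varphi_A\in C^{2,1/2}(S^4)$, depending smoothly on $AA^T$ and equal to $\kappa$ and $z$ at $A=0$, with the following property. If $w_A=r^{\kappa(A)}\varphi_A$ and $W_A(X)=w_A(x-Ay)$, then $\mathbb F(D^2W_A)=0$.*

*The map $A\mapsto W_A$ is $C^1$ with values in $C(\bar B_1)$. Its derivative at $0$ is $A\mapsto-(Ay)\cdot Dw$.*

*Proof.* We must solve $F(D^2w_A)+AA^T:D^2w_A=0$ on $S^4$. We look for $\varphi_A\in z+z^\perp$, where $\perp$ refers to $\nu$. At $A=0$ the linearization in the degree and the profile is
$$(\dot\kappa,\dot\varphi)\longmapsto\mu'(\kappa)\dot\kappa\,z+(\mathcal D+m)\dot\varphi .$$
By Proposition 3.5 this is an isomorphism from $\mathbb R\oplus(z^\perp\cap C^{2,1/2})$ to $C^{0,1/2}$. The implicit function theorem gives $\kappa(A)$ and $\varphi_A$.

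Since $\kappa(A)>1$, the function $W_A$ is $C^1$ and Lemma 2.2 applies. The last statement holds because $w_A$ depends on $A$ only through $AA^T$. ∎

### 5.2 Moving the singularity

The next lemma shows that a solution close to a cone is closer, at a smaller scale, to a cone with a displaced singularity.

**Lemma 5.2.** *There are $\lambda\in(0,\frac18)$ and $\omega,\varepsilon_0,C>0$ such that the following holds. Let $|A|\le\varepsilon_0$ and $0<\varepsilon\le\varepsilon_0$. Let $u$ be continuous on $B_1$ with*
$$|\mathbb F(D^2u)|\le\omega\varepsilon,\qquad|u-W_A|\le\varepsilon .$$
*Then there are $\xi,A',c$ and an affine function $\ell$ with $|\xi|+|A'-A|+|c-1|+\|\ell\|\le C\varepsilon$, such that*
$$\bigl|u((\xi,0)+X)-\ell(X)-cW_{A'}(X)\bigr|\le c\,\varepsilon\lambda^{\kappa(A')+\delta}\qquad\text{for }|X|\le\lambda .$$

*Proof.* Choose $\lambda$ with $C_1\lambda^\delta\le\frac12$, and let $C$ be a large multiple of $C_1$. Suppose the claim fails for a sequence $u_j$ with $A_j,\varepsilon_j,\omega_j\to0$.

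By Theorem 2.3, a subsequence of $v_j=(u_j-W_{A_j})/\varepsilon_j$ converges locally uniformly to a continuous function $v$ with $|v|\le1$.

Suppose a test function $\varphi$ touches $v$ strictly from below at a point with $x\ne0$. Then at nearby points
$$\mathbb F(D^2W_{A_j}+\varepsilon_jD^2\varphi)\le\omega_j\varepsilon_j .$$
Divide by $\varepsilon_j$ and use Proposition 3.7. In the limit we get $(L+\Delta_y)\varphi\le0$ at the touching point. Test functions touching from above are treated in the same way. So $v$ solves $(L+\Delta_y)v=0$ on $\{x\neq0\}$.

Let $\ell,\xi,A,c$ be given by Proposition 4.2, and let $R$ be the remainder there. By Lemma 5.1 we have, uniformly on $B_{1/4}$,
$$u_j(X)=(1+\varepsilon_jc)\,W_{A_j+\varepsilon_jA}\bigl(X-\varepsilon_j(\xi,0)\bigr)+\varepsilon_j\ell(X)+\varepsilon_jR(X)+o(\varepsilon_j).$$
On $B_\lambda$ we have $|R|\le\frac12\lambda^{\kappa+\delta}$. So $u_j$ satisfies the conclusion for large $j$, which is a contradiction. ∎

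**Proposition 5.3.** *There is $C$ such that the following holds for small $\varepsilon$. Let $u$ be continuous on $B_2$ with $|\mathbb F(D^2u)|\le\varepsilon$ and $|u-w|\le\varepsilon$. Then for every $y$ with $|y|<\frac12$ there are $\xi(y),A,c$ and an affine function $\ell$, with $|\xi(y)|+|A|+|c-1|\le C\varepsilon$, such that*
$$\bigl|u((\xi(y),y)+X)-\ell(X)-cW_A(X)\bigr|\le C\varepsilon|X|^{\kappa(A)+\delta}\qquad\text{for }|X|\le\tfrac34 . \tag{7}$$
*In particular, with $\gamma=\kappa/2$, the function $u$ is not $C^{1,\gamma}$ in any neighbourhood of $(\xi(y),y)$.*

*Proof.* We may assume $\omega\le1$. Put $\epsilon_j=\omega^{-1}\varepsilon\lambda^{j\delta}$. We construct points $X_j=(x_j,y)$, matrices $A_j$, numbers $b_j>0$ and affine functions $\ell_j$ such that
$$u_j(X)=b_j^{-1}(u-\ell_j)(X_j+\lambda^jX)$$
satisfies the hypotheses of Lemma 5.2 with $A_j$ and $\epsilon_j$. We start with $x_0=0$, $A_0=0$, $b_0=1$ and $\ell_0=0$.

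Given $u_j$, Lemma 5.2 provides $\xi,A_{j+1},c_j,\ell$, and we set
$$u_{j+1}(X)=\frac{u_j((\xi,0)+\lambda X)-\ell(\lambda X)}{c_j\lambda^{\kappa(A_{j+1})}} .$$
By homogeneity of the cone, $|u_{j+1}-W_{A_{j+1}}|\le\epsilon_{j+1}$. Since $\mathbb F$ is homogeneous, the bound on $|\mathbb F(D^2u_j)|$ is multiplied by $c_j^{-1}\lambda^{2-\kappa(A_{j+1})}$. This factor is at most $\lambda^\delta$ for small $\varepsilon$, because $2-\kappa>2\delta$. Finally $|A_j|\le C\sum\epsilon_i\le\varepsilon_0$. So the induction continues.

The changes at step $j$ obey
$$|X_{j+1}-X_j|\le C\epsilon_j\lambda^j,\qquad |A_{j+1}-A_j|+|c_j-1|\le C\epsilon_j,$$
and $|\ell_{j+1}-\ell_j|\le C\epsilon_jb_j$ on $B_{\lambda^j}(X_j)$.

Hence $X_j\to(\xi(y),y)$ and $A_j\to A$. Moreover $b_j\lambda^{-j\kappa(A)}$ converges to some $c$, with error $O(\epsilon_j)$. Since $\kappa(A)>1$, the $\ell_j$ also converge, with error $O(\epsilon_jb_j)$ on $B_{\lambda^j}(X_j)$. It follows that the left side of (7) is at most $C\epsilon_j\lambda^{j\kappa(A)}$ for $|X|\le\frac34\lambda^j$. This proves (7).

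For small $\varepsilon$ we have $1<\kappa(A)<1+\gamma$. As $W_A\not\equiv0$, the last statement follows. ∎

### 5.3 Regularity away from the singular set

Fix $\alpha\in(0,1)$, and let $\mathcal Z=\{|x|<\frac12,\ |y|<\frac12\}$.

**Lemma 5.4.** *There is $\varepsilon_2>0$ with the following property. Let $G_\varepsilon(D^2u)=f$ in $B_{3/4}$, and let $\varepsilon$, $\|f\|_{C^\alpha}$, $|A|$ and $|c-1|$ be at most $\varepsilon_2$. Let $X_0=(x_0,y_0)$ satisfy $|X_0|\le\frac35$ and $d=|x_0-Ay_0|>0$. If*
$$|u-\ell-cW_A|\le\varepsilon_2d^{\kappa(A)}\qquad\text{on }B_{d/8}(X_0)$$
*for some affine function $\ell$, then $u$ is $C^2$ near $X_0$.*

*Proof.* Let $v(X)=d^{-\kappa(A)}(u-\ell)(X_0+dX)$. By (6) it solves $G_{\varepsilon'}(D^2v)=\tilde f$ with $\varepsilon'\le\varepsilon$ and $\|\tilde f\|_{C^\alpha}\le\varepsilon_2$. On $B_{1/8}$ it is within $\varepsilon_2$ of $cw_A(e+x-Ay)$, where $|e|=1$.

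Let $\Pi$ be the second order Taylor polynomial of the latter function at $0$. For small $R$, the function $R^{-2}(v-\Pi)(RX)$ is bounded on $B_1$ by $CR^{1/2}+\varepsilon_2R^{-2}$. It solves an equation with the operator $G_{\varepsilon'}(D^2\Pi+\cdot\,)$.

This operator is $O(\varepsilon)$ at $0$. Its second derivatives near $0$ are uniformly bounded, because $F$ is smooth near $\Sigma$. Choose first $R$ and then $\varepsilon_2$ small, and apply Theorem 2.4. ∎

**Proposition 5.5.** *Let $G_\varepsilon(D^2u)=f$ in $B_2$, and let $\varepsilon$, $\sup|u-w|$ and $\|f\|_{C^\alpha}$ be sufficiently small. Then the singular set of $u$ in $\mathcal Z$ is the graph of the map $\xi$ from Proposition 5.3, and $\xi$ is $C^{1,\delta/2}$.*

*Proof.* By (6), Proposition 5.3 applies with some small $\bar\varepsilon$. In particular the points of the graph are singular.

Move the origin to $(\xi(y),y)$. By (7) and Lemma 5.4, every singular point $X_0$ with $|X_0|\le\frac35$ satisfies
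$$|x_0-Ay_0|\le C\bar\varepsilon^{1/2}|X_0|^{1+\delta/2}.$$
Taking $y_0=0$ shows that the slice of $\mathcal Z$ over $y$ contains no other singular point. Taking for $X_0$ another point of the graph gives
$$|\xi(y')-\xi(y)-A(y'-y)|\le C|y'-y|^{1+\delta/2}\qquad\text{for }|y'-y|\le\tfrac12 .$$
The constant does not depend on $y$, so $\xi$ is $C^{1,\delta/2}$. ∎

### 5.4 The parabolic equation

**Proposition 5.6.** *For every $\tau>0$ there is $\varepsilon_3>0$ such that the following holds. Let $\varepsilon\le\varepsilon_3$, and let $u$ solve $\partial_tu=G_\varepsilon(D^2u)$ in $B_3\times(T_1-\tau,T_2+\tau)$ with $|u-w|\le\varepsilon_3$.*

*Then for each $t\in[T_1,T_2]$ the conclusions of Propositions 5.3 and 5.5 hold for $u(t,\cdot)$. The resulting map $\xi(t,y)$ is Hölder continuous in $t$ with exponent $\frac12$.*

*Proof.* By Theorem 2.5, $\partial_tu$ is bounded in $C^{\alpha_1}$. Since $w$ does not depend on $t$, for small $h>0$ we have
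$$|\partial_tu|\le2\varepsilon_3/h+Ch^{\alpha_1}.$$
By interpolation, $\partial_tu(t,\cdot)$ is as small as we like in $C^{\alpha_1/2}(B_2)$ when $\varepsilon_3$ is small.

Each time slice is a viscosity solution of $G_\varepsilon(D^2u)=\partial_tu(t,\cdot)$. To see this, add a large multiple of $\pm(t'-t)^2$ to a spatial test function and use the continuity of $\partial_tu$. So Propositions 5.3 and 5.5 apply, with $\alpha=\alpha_1/2$.

The expansion (7) at time $s$ holds for $u(t,\cdot)$ up to an extra error $C|t-s|$. By Lemma 5.4, $u(t,\cdot)$ is therefore $C^2$ near each point $(x,y)\in\mathcal Z$ with $|x-\xi(s,y)|^2>C'|t-s|$. Hence $|\xi(t,y)-\xi(s,y)|^2\le C'|t-s|$. ∎

### 5.5 What remains open?

Our operator is built for the purpose. Unlike the operators in [12, 14], it is not constructed to depend only on the eigenvalues of $D^2u$. We do not know whether stable singularities exist for such equations. We also do not know the optimal time regularity of $\xi$, and our argument says nothing about dimensions three and four.

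### 5.6 The main result

We now combine Propositions 5.3, 5.5 and 5.6.

**Theorem 5.7.** *Let $n\ge5$. There are a smooth uniformly elliptic $G:\mathrm{Sym}(n)\to\mathbb R$ with $G(0)=0$, numbers $\gamma\in(0,1)$ and $\varepsilon>0$, and a nonempty open set $\mathcal O\subset C(\partial B_3)$, such that the following hold.*

(i) *If $u\in C(\bar B_3)$ has boundary values in $\mathcal O$ and satisfies $|G(D^2u)|\le\varepsilon$, then $u\notin C^{1,\gamma}(B_1)$. In particular this applies to solutions of every equation whose operator and right hand side are uniformly close to those of $G(D^2u)=0$.*

(ii) *If in addition $G(D^2u)=0$, then the singular set of $u$ in $\mathcal Z$ is a $C^1$ graph over $\{|y|<\frac12\}$, which is a single point when $n=5$. At each of its points $u$ has a conical expansion (7).*

(iii) *Let $u$ be a continuous solution of $\partial_tu=G(D^2u)$ on $\bar B_3\times[0,\infty)$, with time independent boundary values in $\mathcal O$ and arbitrary initial value. Then for every sufficiently large $t$ we have $u(t,\cdot)\notin C^{1,\gamma}(B_1)$, and its singular set in $\mathcal Z$ is as in (ii). This set depends Hölder continuously on $t$.*

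(iv) *For all $0<\tau<T$ there is a nonempty set of initial values in $C_c^\infty(\mathbb R^n)$, open for the supremum norm, with the following property. The bounded solution of $\partial_tu=G(D^2u)$ on $\mathbb R^n$ is smooth for a short time, but for every $t\in[\tau,T]$ we have $u(t,\cdot)\notin C^{1,\gamma}(B_1)$, with singular set in $\mathcal Z$ as in (ii).*

*Proof.* Let $\gamma=\kappa/2$. For a small $\varepsilon$, take $G=G_\varepsilon$ and
$$\mathcal O=\{g\in C(\partial B_3):\ \sup|g-w|<\varepsilon\}.$$

For (i) and (ii), use (6) and compare $u$ with $w\pm C\varepsilon(10-|X|^2)$. This gives $|u-w|\le C\varepsilon$. Now apply Propositions 5.3 and 5.5.

For (iii), compare $u$ with
$$w\pm(C\varepsilon+Ke^{-ct})(10-|X|^2),$$
where $c>0$ is small and $K$ depends on the initial value. For large $t$ this gives $|u-w|\le C\varepsilon$. Apply Proposition 5.6 with $\tau=1$.

For (iv), let $\varepsilon'$ be small and put $K=\varepsilon/\varepsilon'$. Consider the set of $u_0\in C_c^\infty(\mathbb R^n)$ with
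$$\sup_{\mathbb R^n}\frac{|K^{-1}u_0-w|}{(1+|X|^2)^2}<\varepsilon'.$$
It is open for the supremum norm, and it is nonempty because $w$ is continuous and $|w|\le|X|^\kappa$. The solution $u$ with initial value $u_0$ is smooth for a short time, by the classical local theory [11, Ch. 8] and uniqueness.

By (6), $\tilde u=u/K$ solves $\partial_t\tilde u=G_{\varepsilon'}(D^2\tilde u)$. For large $C$ independent of $\varepsilon'$, the functions
$$w\pm\varepsilon'e^{Ct}(1+|X|^2)^2$$
are a supersolution and a subsolution of this equation. They tend to $\pm\infty$ as $|X|\to\infty$, so they enclose $\tilde u$. Hence $|\tilde u-w|\le100\,\varepsilon'e^{C(T+\tau)}$ on $B_3\times(0,T+\tau)$. For small $\varepsilon'$, Proposition 5.6 applies with $T_1=\tau$ and $T_2=T$. ∎
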